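\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,lmodern,enumitem,mathrsfs,mathtools,amsmath,amsthm,amssymb,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\V}{\mathsf{V}}
\newcommand{\Hb}{\overline{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sgn}{sgn}

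\title{Invariant measures and KPZ exponents\\ for stochastic conservation laws with general flux}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study viscous conservation laws on the line driven by smooth Gaussian kicks. The flux is any smooth Lipschitz function, not necessarily convex, and the diffusivity may depend on the solution. We prove that every mean carries exactly one ergodic invariant measure, which attracts all ergodic data with that mean. For a broad class of strictly convex fluxes and constant diffusivity, we establish the KPZ exponents: for almost every mean, the height at time $n$ has variance of exact order $n^{2/3}$ and correlation length of order $n^{2/3}$. There is no Cole--Hopf transform, explicit invariant measure, or small parameter. Both results rest on a bound of Brownian order for height increments, which is uniform in time and holds in every dimension.
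\end{abstract}

\section{Introduction}

We study the large-scale behavior of the equation
\begin{equation}\label{eq:u}
\partial_t u=\partial_x\big[\kappa(u)\partial_x u-H(u)+V(t,x)\big],\qquad x\in\R,
\end{equation}
and of its height function $h$, which satisfies $\partial_x h=u$. The diffusivity $\kappa$ is smooth and uniformly elliptic. The flux, or Hamiltonian, $H$ is smooth and globally Lipschitz. The forcing $V$ consists of independent Gaussian kicks at integer times, each smooth and of finite range in space. The hypotheses are listed in Section~\ref{sec:assumptions}.

Bakhtin and Khanin \cite{BK18} made two predictions for such equations with a general convex Hamiltonian. First, each mean should carry a unique stationary solution, which is attracting. Second, the height should obey the scaling of Kardar, Parisi, and Zhang \cite{KPZ86}: at time $t$ it should fluctuate by $t^{1/3}$ and be correlated over distances $t^{2/3}$.

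On the torus the first prediction is well understood \cite{EKMS00,GIKP05}. On the line it is known for the Burgers equation \cite{BCK14,BL19,DGR21,Li26}, where Galilean invariance carries any mean to any other. For general $\kappa$ and $H$, Drivas, Dunlap, Graham, La, and Ryzhik \cite{DDGLR} proved that each mean carries at most one ergodic invariant measure, and that the means which do carry one form an unbounded set. They left open whether every mean occurs and whether the measures attract. The obstacle is phase separation. A solution started from a constant $a$ might break into ever longer intervals on which it resembles stationary solutions with means above and below $a$. For convex Hamiltonians this is tied to corners of the shape function, which have been excluded in several models \cite{BD23,OAI26,JRS26}. Those arguments use a minimization over paths, which is not available when $H$ is nonconvex or $\kappa$ is nonconstant.

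Less is known about the second prediction. The exponents have been established for exactly solvable models and for some models with explicit invariant measures; see for instance \cite{CG06,BQS11,BKS12,LNS23}. With spatially smooth forcing, no formula for the invariant measure is known. For growth models of this kind, the best upper bounds on the variance that we know of have order $t/\log t$ \cite{Cha21,GK22}.

Our main result addresses both questions. Let $h_a$ be the height started from $h_a(0,x)=ax$.

\begin{thm}\label{thm:main}
Let $\kappa$, $H$, and $V$ satisfy Assumptions \ref{as:kappa}--\ref{as:V}.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every $a\in\R$, equation \eqref{eq:u} has exactly one ergodic, spatially homogeneous invariant measure with mean $a$. It attracts every stationary ergodic initial condition with mean $a$. If $v$ has this law, then $\Var\int_0^L v\le CL$ for all $L>0$.
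\item Suppose in addition that $\kappa$ is constant, that $H''(u)\ge ce^{-C|u|}$, and that the covariance of a kick is a nonincreasing function of distance. Then for Lebesgue-almost every $a$, and for all large $n$ and $x$,
\[
\Var h_a(n,0)\asymp n^{2/3},\qquad \Var\big(h_a(n,x)-h_a(n,0)\big)\asymp\min\{x,n^{2/3}\}.
\]
\end{enumerate}
\end{thm}

Here $\asymp$ means that the ratio of the two sides lies between positive constants that do not depend on $n$ or $x$. Part (ii) applies to $H(u)=\sqrt{1+u^2}$ at every noise strength. Up to the change $h\mapsto-h$, this is the law of growth in the normal direction from which the KPZ equation was derived in \cite{KPZ86}.

\begin{rem}
Sharper statements appear in Section~\ref{sec:results}. In particular, the existence of stationary solutions and the upper bounds hold in every dimension. Several things are not proved. The Lipschitz hypothesis is essential in Lemma~\ref{lem:swap}. It excludes the Burgers flux and the superlinear fluxes of \cite{DDGLR}, a paper that also allows non-Gaussian kicks. We do not remove the exceptional null set in (ii), and we do not identify a limit law.
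\end{rem}

The starting point is an integration by parts formula. It expresses the gradient of the covariance of $h$ as an antisymmetric functional of two independent diffusions in the same environment. Gu and Quastel \cite{GQ24} derived this formula for the KPZ equation from the Feynman--Kac representation. They observed that the two paths stop contributing once they meet, and they used this to reprove the invariance of white noise. We show that the formula needs only translation invariance, so that it holds for any $H$ and $\kappa$. We then bound the functional uniformly in time, at fixed correlation length and in any dimension. Each time the two diffusions come close, they have a definite chance of exchanging their futures, and this destroys a definite fraction of the antisymmetric part of their law. The resulting Brownian bound rules out phase separation. It also takes the place of the explicit invariant measure in exit point arguments in the spirit of \cite{CG06,BQS11}. The lower bound in (ii) uses two more ideas from earlier work: the shear argument of Bakhtin and Dow \cite{BD23}, and the local comparison with stationary solutions of Cator and Pimentel \cite{CP15}.

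Section~\ref{sec:setting} contains the hypotheses and the precise results. Section~\ref{sec:wp} collects the deterministic theory. Section~\ref{sec:existence} proves the Brownian bound and existence, Section~\ref{sec:unique} proves uniqueness and attraction, and Section~\ref{sec:kpz} establishes the exponents.

\section{Setting and main results}\label{sec:setting}

We work with the height function, and we allow any dimension $d\ge1$:
\begin{equation}\label{eq:h}
\partial_t h=\nabla\cdot\K(\nabla h)-H(\nabla h)+V,\qquad x\in\R^d.
\end{equation}
When $d=1$ and $\K'=\kappa$, the derivative $u=\partial_xh$ solves \eqref{eq:u}.

\subsection{Function spaces}

Let $\X$ be the separable Banach space of continuous functions on $\R^d$ with $f(x)=o(|x|^2)$ at infinity, with norm $\sup_x|f(x)|/(1+|x|^2)$. Let $\X_0=\{f\in\X: f(0)=0\}$.

\subsection{Assumptions}\label{sec:assumptions}

\begin{assumption}[Diffusivity]\label{as:kappa}
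The map $\K\colon\R^d\to\R^d$ is smooth. Its Jacobian $\kappa$ is symmetric, and $\kappa_0I\le\kappa\le\kappa_0^{-1}I$ for some $\kappa_0>0$.
\end{assumption}

\begin{assumption}[Hamiltonian]\label{as:H}
The function $H\colon\R^d\to\R$ is smooth, and $|\nabla H|\le\Lambda<\infty$.
\end{assumption}

\begin{assumption}[Forcing]\label{as:V}
We have $V=\sum_{k\in\Z}\V_k(x)\delta(t-k)$ with $\V_k=\varrho*W_k$. The $W_k$ are independent white noises on $\R^d$, and $\varrho\in C_c^\infty(\R^d)$ is not identically zero.
\end{assumption}

The covariance $R(y-y')=\int\varrho(y-w)\varrho(y'-w)\,dw$ of a kick is smooth and even. Fix $r>0$ such that $R$ vanishes outside the ball of radius $r$. The next hypothesis is used only for the KPZ exponents.

\begin{assumption}[Convex case]\label{as:convex}
We have $\K(p)=\kappa p$ for a constant $\kappa>0$, and $\nabla^2H(p)\ge c_He^{-C_H|p|}I$ for some $c_H,C_H>0$.
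\end{assumption}

Assumptions \ref{as:kappa}--\ref{as:V} are in force throughout. Constants $C,c>0$ depend only on $d,\kappa_0,\Lambda$, and $\varrho$. In Theorem~\ref{thm:kpz} and Section~\ref{sec:kpz} they may also depend on $H$ and on the slope $a$.

\subsection{Invariant measures}

Let $S_t$ be the semigroup of the unforced equation on $\X$, constructed in Proposition~\ref{prop:wp}. A solution of \eqref{eq:h} is defined by
\[
h(k+t,\cdot)=S_t\big(h(k,\cdot)+\V_k\big),\qquad k\in\Z,\quad 0<t\le1.
\]
Thus $h(k,\cdot)$ is the state just before the $k$th kick. Initial data are independent of the subsequent kicks. We write $h_a$ for the \emph{flat} solution, with $h_a(0,x)=a\cdot x$.

The sequence $h(n,\cdot)-h(n,0)$ is a Markov chain on $\X_0$. A law on $\X_0$ is \emph{homogeneous} if it is preserved by all the maps $f\mapsto f(\cdot+z)-f(z)$. Invariant laws of the chain are carried by smooth functions. Let $\overline{\mathscr P}$ be the set of homogeneous invariant laws with $\E|\nabla f(0)|<\infty$. The \emph{mean} of such a law is $\E\nabla f(0)$. As in \cite{DDGLR}, we call the extreme points of $\overline{\mathscr P}$ \emph{ergodic}.

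\subsection{Main results}\label{sec:results}

The first theorem requires neither convexity nor $d=1$.

\begin{thm}\label{thm:existence}
For all $a\in\R^d$ and all integers $n\ge0$, the field $B(x)=h_a(n,x)-h_a(n,0)-a\cdot x$ satisfies
\begin{equation}\label{eq:brownian}
\E e^{\theta B(x)}\le e^{C\theta^2|x|}\qquad\text{for all }\theta\in\R,\ x\in\R^d.
\end{equation}
For every $a$ there is $\nu_a\in\overline{\mathscr P}$ with mean $a$ such that $B(x)=f(x)-a\cdot x$ satisfies \eqref{eq:brownian} when $f\sim\nu_a$. Moreover, there is a Lipschitz function $\Hb\colon\R^d\to\R$ such that
\begin{equation}\label{eq:homog}
\E|h_a(n,0)+n\Hb(a)|\le C\sqrt n.
\end{equation}
\end{thm}

On the line, these are all the ergodic measures, and the one force--one solution principle holds.

\begin{thm}\label{thm:unique}
Let $d=1$. The ergodic elements of $\overline{\mathscr P}$ are exactly the measures $\nu_a$, $a\in\R$. For each $a$ there is a stationary process $U_a$, measurable with respect to $(\V_k)_{k<0}$, with $\int_0^\cdot U_a\sim\nu_a$ and the following property. Let $v$ be an integrable stationary process, independent of $V$, whose spatial average is $a$ almost surely. If $u^{(n)}$ solves \eqref{eq:u} with $u^{(n)}(-n,\cdot)=v$, then
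\[
\lim_{n\to\infty}\E|u^{(n)}(0,x)-U_a(x)|=0\qquad\text{for all }x\in\R.
\]
If $a<b$, then $U_a\le U_b$ almost surely.
\end{thm}

Now suppose that Assumption~\ref{as:convex} holds. Following \cite{BK18}, the \emph{polymer} of a solution $h$ from the point $(n,x)$ is the diffusion
\begin{equation}\label{eq:polymer}
dX_s=-\nabla H\big(\nabla h(n-s,X_s)\big)\,ds+\sqrt{2\kappa}\,d\beta_s,\qquad X_0=x,\quad 0\le s\le n,
\end{equation}
where $\beta$ is an independent Brownian motion. The symbols $\E$ and $\P$ include the average over $\beta$. We will see that $\Hb$ is convex. Call $a$ \emph{regular} if $\Hb$ has a second-order Taylor expansion at $a$. By Alexandrov's theorem, almost every $a$ is regular.

\begin{thm}\label{thm:kpz}
Let Assumption~\ref{as:convex} hold, let $a$ be regular, and let $X$ be the polymer of $h_a$ from $(n,0)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item In every dimension, for all $n\ge1$,
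\[
\Var h_a(n,0)\le Cn^{2/3},\qquad \E|X_n+n\nabla\Hb(a)|\le Cn^{2/3}.
\]
\item Suppose that $d=1$ and that $R$ is nonincreasing on $[0,\infty)$. Then $\Hb''(a)>0$, and for $n,x\ge C$,
\begin{gather*}
\Var h_a(n,0)\asymp n^{2/3},\qquad \E|X_n+n\Hb'(a)|\asymp n^{2/3},\\
\Var\big(h_a(n,x)-h_a(n,0)\big)\asymp\min\{x,n^{2/3}\}.
\end{gather*}
\end{enumerate}
\end{thm}

The condition on $R$ holds, for example, if $\varrho$ is even and nonincreasing on $[0,\infty)$. Theorem~\ref{thm:main} follows from these three theorems.

\section{Well-posedness theory}\label{sec:wp}

\subsection{Linear equations}

We call the equation
\begin{equation}\label{eq:linear}
\partial_tw=\nabla\cdot(A\nabla w)-\mathbf b\cdot\nabla w
\end{equation}
\emph{admissible} if $A(t,x)$ and $\mathbf b(t,x)$ are measurable, $A$ is symmetric, $\kappa_0I\le A\le\kappa_0^{-1}I$, and $|\mathbf b|\le\Lambda$. By \cite{Aro68}, an admissible equation has a fundamental solution $\Gamma(t,x;s,y)$, which satisfies the Chapman--Kolmogorov identity. It represents every weak solution of polynomial growth, with the usual Duhamel term if there is a bounded source. For $0<\tau=t-s\le1$,
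\begin{equation}\label{eq:aronson}
c\tau^{-d/2}e^{-C|x-y|^2/\tau}\le\Gamma(t,x;s,y)\le C\tau^{-d/2}e^{-c|x-y|^2/\tau}.
\end{equation}
Constants solve \eqref{eq:linear}, so $\Gamma(t,x;s,\cdot)$ is a probability density. We call $\Gamma$ an \emph{admissible kernel}.

Iterating \eqref{eq:aronson} gives $\int e^{|x-y|}\Gamma\,dy\le e^{C(1+\tau)}$, and hence $\Gamma\le C\min\{1,e^{C\tau-|x-y|}\}$ for $\tau\ge1$. So there are fixed functions $\overline\Gamma_\tau$, with exponential tails, such that every admissible kernel satisfies
\begin{equation}\label{eq:crude}
\Gamma(t,x;s,y)\le\overline\Gamma_\tau(x-y),\qquad \int\overline\Gamma_\tau\le C(1+\tau)^d,\qquad \int|x-y|\,\Gamma(t,x;s,y)\,dy\le C(1+\tau).
\end{equation}

The kernel depends continuously on the coefficients. That is, if admissible coefficients converge almost everywhere, then $\int\Gamma(t,x;s,y)f(y)\,dy$ converges for each $f\in\X$. This follows from the interior energy and H\"older estimates, the bound \eqref{eq:aronson}, and uniqueness for the limiting equation.

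\subsection{The nonlinear equation}

If $h$ and $\tilde h$ solve the unforced equation, then $\tilde h-h$ solves an admissible equation. Its coefficients $A$ and $\mathbf b$ are the averages of $\kappa$ and $\nabla H$ over the segment from $\nabla h$ to $\nabla\tilde h$. Each derivative $\partial_ih$ solves the \emph{linearized equation}, which is \eqref{eq:linear} with $A=\kappa(\nabla h)$ and $\mathbf b=\nabla H(\nabla h)$. We write $\Gamma^h$ for its kernel.

\begin{prop}\label{prop:wp}
For each $f\in\X$, the unforced equation has a unique solution $S_tf$ with data $f$ that is continuous for $t\ge0$, smooth for $t>0$, and locally in time bounded in $\X$. Each $S_t$ is Lipschitz on $\X$. If $f_j\to f$ in $\X$, then $\nabla S_tf_j\to\nabla S_tf$ locally uniformly in $\{t>0\}$. For all $a,x\in\R^d$,
\begin{equation}\label{eq:gradient}
|\nabla S_1f(x)-a|\le C\int e^{-|y|}\,|f(x+y)-f(x)-a\cdot y|\,dy.
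\end{equation}
\end{prop}

\begin{proof}
For $f\in C_c^\infty$ there is a bounded classical solution \cite[Chapter V, \S8]{LSU}. Differences of solutions are represented by admissible kernels. This gives uniqueness, and it shows that $S_t$ is Lipschitz in the norm of $\X$. So $S_t$ extends to $\X$ by density.

Let $w(t,z)=S_tf(z)-f(x)-a\cdot(z-x)+tH(a)$, which is a difference of two solutions. By \eqref{eq:aronson}, the right side of \eqref{eq:gradient} bounds $|w|$ on $\{\frac12\le t\le1,\ |z-x|\le2\}$. Caccioppoli's inequality then bounds $\nabla w$ in $L^2$ on a smaller cylinder. Each $\partial_iw$ solves the linearized equation, so the De Giorgi--Nash--Moser estimates bound it in $C^\alpha$ on a still smaller cylinder. This proves \eqref{eq:gradient}. The same argument applies at every positive time, and Schauder theory then gives local bounds on all derivatives. These bounds pass to limits in $\X$ and give the remaining claims.
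\end{proof}

Let $h$ and $\tilde h$ be solutions with kicks $\V_k$ and $\tilde\V_k$ in $\X$. For some admissible kernel $\Gamma$,
\begin{equation}\label{eq:difference}
(\tilde h-h)(t,x)=\int\Gamma(t,x;0,y)(\tilde h-h)(0,y)\,dy+\sum_{0\le k<t}\int\Gamma(t,x;k,y)(\tilde\V_k-\V_k)(y)\,dy.
\end{equation}
As the data and kicks of $\tilde h$ converge in $\X$ to those of $h$, the kernel $\Gamma$ converges to $\Gamma^h$. We record two consequences. First, the derivative of $h(n,x)$ with respect to $\V_k$ in the direction $f\in\X$ is $\int\mu_k^xf$, where
\begin{equation}\label{eq:mu}
\mu_k^x(y)\coloneqq\Gamma^h(n,x;k,y).
\end{equation}
Second, take for $\tilde h$ a small translate of $h$. If the components of $\nabla h(k,\cdot)$ lie in $\X$, we obtain
\begin{equation}\label{eq:gradrep}
\nabla h(t,x)=\int\Gamma^h(t,x;k,y)\big[\nabla h(k,y)+\nabla\V_k(y)\big]\,dy,\qquad k<t\le k+1.
\end{equation}
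By \eqref{eq:gradient}, this condition holds whenever $h(k,\cdot)$ is in the range of $S_1$.

\section{Existence of spacetime-stationary solutions}\label{sec:existence}

In Sections \ref{sec:ibp}--\ref{sec:bound}, we fix $a\in\R^d$ and $n\ge1$, write $h(x)=h_a(n,x)$, and define $\mu_k^x$ by \eqref{eq:mu} for the solution $h_a$. The field $h(x)-a\cdot x$ is stationary. By \eqref{eq:difference}, \eqref{eq:crude}, and \eqref{eq:gradient}, the variables $h(x)$ and $\nabla h(x)$ have Gaussian tails, for now with constants that depend on $n$.

\subsection{Integration by parts}\label{sec:ibp}

Define the random vector
\begin{equation}\label{eq:omega}
\omega(x,x')=\sum_{k=0}^{n-1}\iint\nabla R(y-y')\,\mu_k^x(y)\,\mu_k^{x'}(y')\,dy\,dy'.
\end{equation}
Since $\nabla R$ is odd, $\omega(x,x)=0$. For the KPZ equation, the following identity is due to Gu and Quastel \cite[Section 3]{GQ24}.

\begin{lem}\label{lem:ibp}
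Suppose that $\phi\in C^1(\R^2)$ and its gradient grow at most exponentially. Then, with $\phi$ and $\partial_j\phi$ evaluated at $(h(x_1),h(x_2))$,
\[
\E\big[\phi\,(\nabla h(x)-a)\big]=\sum_{j=1}^2\E\big[\partial_j\phi\;\omega(x,x_j)\big].
\]
\end{lem}

\begin{proof}
We use Malliavin calculus for the white noise on $\{0,\dots,n-1\}\times\R^d$; see \cite[Chapter 1]{Nua06}. Put $F=\phi(h(x_1),h(x_2))$ and $G=h(x)$. By \eqref{eq:difference}, $G$ is Lipschitz along Cameron--Martin directions. Hence $G\in\mathbb D^{1,2}$, and its Malliavin derivative is its directional derivative \cite[Section 5.11]{Bog98}. By \eqref{eq:mu},
\[
D_{k,w}G=\int\mu_k^x(y)\varrho(y-w)\,dy.
\]
In particular, $\nabla_wDG$ is bounded in $L^2(dw)$. The chain rule gives $F\in\mathbb D^{1,2}$.

Write the chaos expansions as $F=\sum_mI_m(f_m)$ and $G=\sum_mI_m(g_m)$, with symmetric kernels. Since $\nabla_wDG$ is square integrable, $g_m$ has a square integrable gradient in its first spatial variable. By symmetry the same holds in each variable.

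Now translate all the noises by $z$. This turns $G$ into $h(x+z)-a\cdot z$, and it replaces each spatial argument $w_i$ of $g_m$ by $w_i-z$. The map $z\mapsto h(x+z)-a\cdot z$ is differentiable in $L^2(\P)$. Therefore the $m$th chaos kernel of $\nabla h(x)-a$ is $-\sum_{i=1}^m\nabla_{w_i}g_m$, and
\[
\E\big[F(\nabla h(x)-a)\big]=-\sum_m m\cdot m!\,\langle f_m,\nabla_{w_1}g_m\rangle=-\E\sum_k\int D_{k,w}F\;\nabla_wD_{k,w}G\,dw.
\]
To finish, insert the formulas for $DF$ and $DG$ and use $\int\nabla\varrho(y-w)\varrho(y'-w)\,dw=\nabla R(y-y')$.
\end{proof}

\subsection{Exchange bound}

The sum \eqref{eq:omega} has $n$ terms, but it is bounded independently of $n$. To state this, extend the linearized equation to $-1<t<0$ by taking $A=\kappa(a)$ and $\mathbf b=\nabla H(a)$ there. This defines $\mu_{-1}^x$.

\begin{lem}\label{lem:swap}
For every realization of the noise, all $x,x'\in\R^d$, and every unit vector $e$,
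\[
|\omega(x,x')|\le C\iint\one\{e\cdot y\le e\cdot y'\}\,\mu_{-1}^x(y)\,\mu_{-1}^{x'}(y')\,dy\,dy'\le C.
\]
\end{lem}

\begin{proof}
Let $\sigma_k=\mu_k^x\otimes\mu_k^{x'}-\mu_k^{x'}\otimes\mu_k^x$ and $N_k=\iint_{|y-y'|\le r}|\sigma_k(y,y')|\,dy\,dy'$. Because $\nabla R$ is odd and supported in the ball of radius $r$,
\[
|\omega(x,x')|=\frac12\Big|\sum_{k=0}^{n-1}\iint\nabla R(y-y')\,\sigma_k(y,y')\,dy\,dy'\Big|\le C\sum_{k=0}^{n-1}N_k.
\]

Fix $k$ and let $P_y=\Gamma^{h_a}(k,y;k-1,\cdot)$. The Chapman--Kolmogorov identity and the antisymmetry of $\sigma_k$ give
\[
\sigma_{k-1}=\frac12\iint\sigma_k(y,y')\,\big(P_y\otimes P_{y'}-P_{y'}\otimes P_y\big)\,dy\,dy'.
\]
The difference in parentheses has $L^1$ norm at most $2$. If $|y-y'|\le r$, then $\int P_y\wedge P_{y'}\ge c$ by \eqref{eq:aronson}. Both products dominate $(P_y\wedge P_{y'})^{\otimes2}$, so the norm is then at most $2-2c^2$. Hence
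\[
\|\sigma_{k-1}\|_1\le\|\sigma_k\|_1-c^2N_k.
\]
Summing over $k$ gives $c^2\sum_kN_k\le2-\|\sigma_{-1}\|_1$. Finally, let $p$ be the double integral in the statement. Testing $\sigma_{-1}$ against $\sgn(e\cdot(y-y'))$ shows that $\|\sigma_{-1}\|_1\ge2-4p$.
\end{proof}

\subsection{Solution bounds}\label{sec:bound}

\begin{prop}\label{prop:bounds}
The field $B(x)=h(x)-h(0)-a\cdot x$ satisfies \eqref{eq:brownian}. Moreover,
\begin{equation}\label{eq:variance}
\Var h_a(n,0)\le C\Big(1+\E\int|y|\,\mu_0^0(y)\,dy\Big).
\end{equation}
\end{prop}

\begin{proof}
Fix a unit vector $e$. By Lemmas \ref{lem:ibp} and \ref{lem:swap} and the identity $\omega(x,x)=0$,
\[
\frac{d}{ds}\E e^{\theta B(se)}=\theta\,\E\big[e^{\theta B(se)}\,e\cdot(\nabla h(se)-a)\big]=-\theta^2\,\E\big[e^{\theta B(se)}\,e\cdot\omega(se,0)\big]\le C\theta^2\,\E e^{\theta B(se)}.
\]
Gr\"onwall's inequality gives \eqref{eq:brownian}.

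Next, $\Cov(h(se),h(0))\to0$ as $s\to\infty$, because white noise is mixing under translations. By Lemma~\ref{lem:ibp}, the derivative of this covariance in $s$ is $\E[e\cdot\omega(se,0)]$. Let $Y$ have density $\E\mu_{-1}^0$, so that $Y+x$ has density $\E\mu_{-1}^x$. If $e\cdot y\le e\cdot y'$, then either $e\cdot y\le s/2$ or $e\cdot y'\ge s/2$. So Lemma~\ref{lem:swap} yields
\[
\Var h(0)\le\int_0^\infty\E|\omega(se,0)|\,ds\le C\int_0^\infty\P(|e\cdot Y|\ge s/2)\,ds\le C\,\E|Y|.
\]
By \eqref{eq:crude}, $\E|Y|\le C+\E\int|y|\,\mu_0^0(y)\,dy$.
\end{proof}

We will often use the following consequence of \eqref{eq:brownian}.

\begin{lem}\label{lem:chaining}
Let $B$ be a continuous field with stationary increments and $B(0)=0$ that satisfies \eqref{eq:brownian}. Then for all $\eps>0$ and $p\ge1$,
\begin{equation}\label{eq:cone}
\Big\|\sup_x\big(|B(x)|-\eps|x|\big)\Big\|_{L^p(\P)}\le\frac{C_p}{\eps}.
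\end{equation}
Consequently, any random point $Y$ satisfies
\begin{equation}\label{eq:randompoint}
\E|B(Y)|\le C(\E|Y|)^{1/2},
\end{equation}
regardless of how $Y$ depends on $B$.
\end{lem}

\begin{proof}
Let $B^*(L)=\sup_{|x|\le L}|B(x)|$. Kolmogorov's chaining argument gives $\|B^*(L)\|_p\le C_p\sqrt L$. With $L_j=2^j\eps^{-2}$, the supremum in \eqref{eq:cone} is at most
\[
B^*(L_0)+\sum_{j\ge1}\big(B^*(L_j)-\eps L_j/2\big)_+\le B^*(L_0)+\sum_{j\ge1}\frac{8B^*(L_j)^4}{(\eps L_j)^3}.
\]
The $j$th term has $L^p$ norm at most $C_p2^{-j}/\eps$, which proves \eqref{eq:cone}. It follows that $\E|B(Y)|\le\eps\E|Y|+C/\eps$, and we optimize over $\eps$.
\end{proof}

\subsection{Construction of the invariant measures}

\begin{proof}[Proof of Theorem~\ref{thm:existence}]
We have proved \eqref{eq:brownian} for $h_a$. By Kolmogorov's criterion and \eqref{eq:cone}, the laws of $h_a(n,\cdot)-h_a(n,0)$ are tight in $\X_0$. They are homogeneous, and the chain is Feller by Proposition~\ref{prop:wp}. So any limit point $\nu_a$ of their Ces\`aro averages is homogeneous and invariant. It inherits \eqref{eq:brownian} by Fatou's lemma. By \eqref{eq:gradient} and invariance, $\nabla f(0)$ is integrable under $\nu_a$. Since \eqref{eq:brownian} forces $\E B(x)=0$, the mean of $\nu_a$ is $a$.

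Let $g_a$ be the solution with $g_a(0,\cdot)\sim\nu_a$, driven by the same kicks as $h_a$. By \eqref{eq:difference}, \eqref{eq:crude}, and \eqref{eq:randompoint}, we have $\E|g_a(n,0)-h_a(n,0)|\le C\sqrt n$. The increments $g_a(n+1,0)-g_a(n,0)$ are identically distributed. So if we set $\Hb(a)=-\E g_a(1,0)$, then
\begin{equation}\label{eq:meang}
\E g_a(n,0)=-n\Hb(a).
\end{equation}
Also, $\Var h_a(n,0)\le Cn$ by \eqref{eq:variance} and \eqref{eq:crude}. Together these facts give \eqref{eq:homog}. Finally, $\Hb$ is Lipschitz because $|h_a(n,0)-h_b(n,0)|\le Cn|a-b|$, again by \eqref{eq:difference} and \eqref{eq:crude}.
\end{proof}

We keep the notation $g_a$ from now on. For $h=h_a$ or $h=g_a$, we have
\begin{equation}\label{eq:tail}
\P\big(|\nabla h(t,x)-a|>M\big)\le Ce^{-cM^2}\qquad\text{for all }t\ge0,\ x\in\R^d,\ M\ge0.
\end{equation}
At integer times this follows from \eqref{eq:gradient}, \eqref{eq:brownian}, and Minkowski's inequality for the sub-Gaussian norm. At other times it then follows from \eqref{eq:gradrep} and \eqref{eq:aronson}.

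\section{Uniqueness and attraction}\label{sec:unique}

In this section $d=1$. We use a quantitative form of $L^1$-contraction.

\begin{lem}\label{lem:contraction}
Let $w$ be the difference of two solutions driven by the same kicks.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $w(0,\cdot)$ is nondecreasing, then so is $w(n,\cdot)$ for every $n\ge1$.
\item Suppose that the derivatives of the two initial conditions are jointly stationary and integrable. Let $m_k=\E|\partial_xw(k,0)|$. For each $L>0$ there is $c_L\in(0,1)$ such that
\begin{equation}\label{eq:contraction}
m_{k+1}\le(1-c_L)\,m_k+c_LL^{-1}\,\E|w(k,L)-w(k,0)|\le m_k.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
The function $w$ solves an admissible equation, with kernel $\Gamma$. Put
\[
F_z(x)=\int_z^\infty\Gamma(k+1,x;k,y)\,dy.
\]
We claim that $F_z$ is the distribution function of a probability measure $q_z$, and that
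\begin{equation}\label{eq:doeblin}
\|q_z-q_{z'}\|_{\mathrm{TV}}\le2(1-c_L)\qquad\text{for }0\le z<z'\le L.
\end{equation}
Here the norm is the total mass of the variation. By continuity of the kernel, we may assume that the coefficients are smooth. The derivative $\eta$ of a solution then satisfies $\partial_t\eta=\partial_x^2(A\eta)-\partial_x(\mathbf b\eta)$. So $q_z$ is the law at time $k+1$ of the diffusion with generator $A\partial_x^2+\mathbf b\partial_x$ started from $z$ at time $k$. Run independent copies from $z$ and $z'$. They must have met if the first ends in $(0,\infty)$ and the second in $(-\infty,0]$. This event has probability $(1-F_z(0))F_{z'}(0)$, which is at least some $c_L>0$ by \eqref{eq:aronson}. Merging the copies when they meet proves \eqref{eq:doeblin}.

By Fubini's theorem, $\partial_xw(k+1,\cdot)=\int q_z\,w(k,dz)$. This proves (i).

For (ii), let $\eta=\partial_xw(k,\cdot)$, let $I_j=[jL,(j+1)L)$, and let $\zeta_j=\int_{I_j}q_z\,\eta(z)\,dz$. Put $s_\pm=\int_{I_0}\eta_\pm$. We pair a mass $\min\{s_+,s_-\}$ of $\eta_+$ with an equal mass of $\eta_-$ and apply \eqref{eq:doeblin}. This gives
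\[
\|\zeta_0\|_{\mathrm{TV}}\le|s_+-s_-|+2(1-c_L)\min\{s_+,s_-\}=(1-c_L)(s_++s_-)+c_L|s_+-s_-|.
\]
By stationarity,
\[
Lm_{k+1}\le\sum_j\E|\zeta_j|(I_0)=\sum_j\E|\zeta_0|(I_{-j})=\E\|\zeta_0\|_{\mathrm{TV}}.
\]
Since $\E(s_++s_-)=Lm_k$ and $s_+-s_-=w(k,L)-w(k,0)$, we obtain \eqref{eq:contraction}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Let $v$ be as in the theorem, and let $h$ start from $\int_0^xv$ at time $0$. We first show that
\begin{equation}\label{eq:attract}
\E|\partial_xh(n,0)-\partial_xh_a(n,0)|\to0.
\end{equation}
Let $v^M$ be the truncation of $v$ at levels $\pm M$, and set $\psi(x)=\int_0^T(1-s/T)\,v^M(x-s)\,ds$. This process is bounded and stationary, and $\psi'(x)=v^M(x)-T^{-1}\int_{x-T}^xv^M$. By the ergodic theorem, $\E|v-a-\psi'|$ is as small as we like when $M$ and $T$ are large. The quantity $m_k$ in Lemma~\ref{lem:contraction} is nonincreasing, so it suffices to prove \eqref{eq:attract} for the initial condition $ax+\psi(x)$. In that case $|h-h_a|\le MT$ at all times, by \eqref{eq:difference}. Then \eqref{eq:contraction} gives $\limsup m_k\le2MT/L$ for every $L$, which proves \eqref{eq:attract}.

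By \eqref{eq:cone}, samples of $\nu_a$ have asymptotic slope $a$ almost surely. So \eqref{eq:attract} applies to $h=g_a$. Extend the stationary chain $g_a(n,\cdot)-g_a(n,0)$ and its kicks to all $n\in\Z$, and let $U_a=\partial_xg_a(0,\cdot)$. After a shift in time, \eqref{eq:attract} says that $U_a$ is the $L^1$ limit of the solutions of \eqref{eq:u} started from the constant $a$ at time $-n$. Hence $U_a$ is a function of $(\V_k)_{k<0}$. A second application of \eqref{eq:attract} gives $u^{(n)}(0,x)\to U_a(x)$ in $L^1$. The ordering $U_a\le U_b$ follows from Lemma~\ref{lem:contraction}(i).

It follows that $\nu_a$ is the only element of $\overline{\mathscr P}$ whose samples have asymptotic slope $a$ almost surely. In particular, $\nu_a$ is extremal. Conversely, let $\nu\in\overline{\mathscr P}$ be extremal. The slope $\lim_{|x|\to\infty}f(x)/x$ exists $\nu$-almost surely, by the ergodic theorem. It is unchanged by translations. It is also unchanged by the dynamics, by \eqref{eq:difference} and the sublinear growth of the kicks. Conditioning on the slope therefore preserves $\overline{\mathscr P}$. So the slope is almost surely a constant $a$, and $\nu=\nu_a$.
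\end{proof}

\section{Fluctuation exponents}\label{sec:kpz}

We now impose Assumption~\ref{as:convex} and prove Theorem~\ref{thm:kpz}.

\subsection{Shears and polymers}

If $h$ solves \eqref{eq:h} and $\xi\in\R^d$, then $h(t,x+\xi t)$ solves \eqref{eq:h} with Hamiltonian $H(p)-\xi\cdot p$ and kicks $\V_k(\cdot+\xi k)$. The new kicks have the same law as the old ones. Hence
\begin{equation}\label{eq:shear}
\text{replacing $H(p)$ by $H(p)-\xi\cdot p$ replaces $\Hb(a)$ by $\Hb(a)-\xi\cdot a$.}
\end{equation}
For flat data, this replacement preserves the law of $h_a(n,\cdot)$ up to a deterministic additive constant. It changes the law of $X_n$ to that of $X_n+n\xi$.

Given the environment, the polymer \eqref{eq:polymer} has density $\Gamma^h(n,x;n-s,\cdot)$ at time $s$. So by \eqref{eq:crude}, any nonnegative random field $\Phi$ that is independent of $\beta$ satisfies
\begin{equation}\label{eq:static}
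\E\int_0^n\Phi(n-s,X_s)\,ds\le Cn^{d+1}\sup_{t,y}\E\Phi(t,y).
\end{equation}

Let $\tilde h$ be a solution with the same kicks as $h$, and with a possibly different Lipschitz Hamiltonian $\tilde H$. The difference $w=\tilde h-h$ does not jump at the kicks. It\^o's formula along the polymer of $h$ gives
\begin{equation}\label{eq:ito}
w(0,X_n)=w(n,x)+\int_0^n\Q\,ds+\M_n,
\end{equation}
where
\[
\Q=\tilde H(\nabla\tilde h)-H(\nabla h)-\nabla H(\nabla h)\cdot\nabla w,\qquad d\M=\sqrt{2\kappa}\,\nabla w\cdot d\beta.
\]
All integrands are evaluated at $(n-s,X_s)$. For flat or stationary solutions, $\M$ is a square integrable martingale, by \eqref{eq:tail} and \eqref{eq:static}.

If $\tilde H=H$, then $\Q\ge0$ by convexity. In that case $w(n-s,X_s)$ is a submartingale for arbitrary data in $\X$, since it is a local submartingale and $w$ grows at most quadratically. Hence
\begin{equation}\label{eq:concave}
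(\tilde h-h)(n,x)\le\int\Gamma^h(n,x;0,y)\,(\tilde h-h)(0,y)\,dy.
\end{equation}
In particular, $a\mapsto h_a(n,0)$ is concave, so $\Hb$ is convex.

\subsection{Upper bound}

Fix a regular $a$. By \eqref{eq:shear} we may assume that $\nabla\Hb(a)=0$. Then
\begin{equation}\label{eq:taylor}
|\Hb(b)-\Hb(a)|\le C|b-a|^2\qquad\text{for }|b-a|\le2.
\end{equation}
The next lemma locates the endpoint of a polymer in terms of heights.

\begin{lem}\label{lem:exit}
Let $|b-a|\le2$ and $|b'-a|\le2$. Let $h$ be $h_b$ or $g_b$, write $h(0,y)=b\cdot y+B(y)$, and let $X$ be the polymer of $h$ from $(n,0)$. Then
\[
(b-b')\cdot X_n\le h(n,0)-h_{b'}(n,0)+|B(X_n)|+\mathcal E,
\]
where $\mathcal E\ge0$ and $\E\mathcal E\le Cn^{1/4}$.
\end{lem}

\begin{proof}
Apply \eqref{eq:ito} with $\tilde h=h_{b'}$, so that $w(0,y)=(b'-b)\cdot y-B(y)$. The inequality then holds with $\mathcal E=(\int_0^n\Q\,ds+\M_n)_-$.

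Call a spacetime point \emph{good} if $|\nabla h|$ and $|\nabla h_{b'}|$ are at most $K\sqrt{\log(n+1)}$ there. Write $\M=\M'+\M''$, where $\M'$ is the integral over the times at which the polymer is at a good point. For a large constant $K$, \eqref{eq:tail} and \eqref{eq:static} give $\E(\M_n'')^2\le C$.

At good points, Assumption~\ref{as:convex} gives $\Q\ge2\kappa\gamma|\nabla w|^2$ with $\gamma=cn^{-1/4}$. At all other points $\Q\ge0$. Thus $\int_0^n\Q\,ds\ge\gamma\langle\M'\rangle_n$. The exponential martingale inequality gives
\[
\P\big(\M_n'+\gamma\langle\M'\rangle_n<-z\big)\le e^{-2\gamma z}.
\]
Therefore $\E\mathcal E\le(2\gamma)^{-1}+C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kpz}\textup{(i)}]
Fix $n$. Let $X$ and $X'$ be the polymers of $h_b$ and $g_b$ from $(n,0)$, and set
\[
\ell(b)=1+\E|X_n|+\E|X_n'|,\qquad \mathcal L(\delta)=\sup_{|b-a|\le\delta}\ell(b).
\]
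Note that $\ell\le Cn$. We apply \eqref{eq:concave} to $h_b$ and $g_b$ in both orders and use \eqref{eq:randompoint}. This gives $\E|g_b(n,0)-h_b(n,0)|\le C\ell(b)^{1/2}$. Combining this with \eqref{eq:variance} and \eqref{eq:meang}, we obtain
\begin{equation}\label{eq:heights}
\E|h(n,0)+n\Hb(b)|\le C\ell(b)^{1/2}\qquad\text{for }h\in\{h_b,g_b\}.
\end{equation}

Let $|b-a|\le\delta\le1$. Apply Lemma~\ref{lem:exit} with $b'=b\pm\delta e_i$ for each coordinate vector $e_i$, take positive parts, and sum. By \eqref{eq:taylor}, \eqref{eq:heights}, and \eqref{eq:randompoint},
\[
\delta\,\mathcal L(\delta)\le C\big(\mathcal L(2\delta)^{1/2}+n\delta^2+n^{1/4}\big).
\]
Let $K_*=\sup_{\delta\ge n^{-1/3}}\mathcal L(\delta)/(n\delta)$, which is finite. For $n^{-1/3}\le\delta\le1$, the last display gives
\[
\frac{\mathcal L(\delta)}{n\delta}\le C\Big(\sqrt{\frac{K_*}{n\delta^3}}+1+\frac{n^{1/4}}{n\delta^2}\Big)\le C\big(\sqrt{K_*}+1\big).
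\]
For $\delta\ge1$ the ratio is at most $C$. Hence $K_*\le C(\sqrt{K_*}+1)$, and so $K_*\le C$. In other words,
\begin{equation}\label{eq:ell}
\ell(b)\le Cn\max\{|b-a|,n^{-1/3}\}.
\end{equation}
We now take $b=a$ and use \eqref{eq:variance}.
\end{proof}

\subsection{Curvature of the effective Hamiltonian}

From now on $d=1$. A Lipschitz Hamiltonian cannot be uniformly convex, so the shear argument of \cite{BD23} needs a bound on the slope that the polymer sees. We obtain it by applying Theorem~\ref{thm:existence} to a nonconvex perturbation of $H$.

\begin{lem}\label{lem:curvature}
For every $a\in\R$ and all sufficiently small $\delta>0$,
\[
\Hb(a+\delta)+\Hb(a-\delta)-2\Hb(a)\ge c\delta^2.
\]
\end{lem}

\begin{proof}
Let $u=\partial_xh_a$, and let $X$ be the polymer of $h_a$ from $(n,0)$. Write
\[
Q(p,u)=H(p)-H(u)-H'(u)(p-u)=\int_u^p(p-q)H''(q)\,dq\ge0.
\]

\emph{Step 1.} We show that
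\begin{equation}\label{eq:palm}
\E\int_0^ne^{C_H|u(n-s,X_s)|}\,ds\le Cn.
\end{equation}
Given $M\ge1$, choose a smooth function $\chi\colon\R\to[0,1]$ with $|\chi'|\le2$ that vanishes on $[-M,M]$ and equals $1$ outside $[-M-1,M+1]$. Let $\tilde h$ be the flat solution of slope $a$ for $\tilde H=H+\chi$, and let $\Delta_n=\E(h_a-\tilde h)(n,0)$.

The difference $h_a-\tilde h$ solves an admissible equation, with $\Lambda+2$ in place of $\Lambda$ and with source $\chi(u)$. By \eqref{eq:crude} and \eqref{eq:tail}, we get $0\le\Delta_m\le Cm^2e^{-c_0M^2}$ for all $m\ge1$ and some $c_0>0$. Applying \eqref{eq:homog} to both Hamiltonians gives $\Delta_n/n\le\Delta_m/m+Cm^{-1/2}$ for $n\ge m$. Take $m=\lceil e^{c_0M^2/2}\rceil$, and use the first bound directly when $n<m$. We find
\[
\Delta_n\le Cne^{-c_0M^2/4}\qquad\text{for all }n\ge1.
\]

On the other hand, \eqref{eq:ito} gives $\Delta_n=\E\int_0^n[\chi(\tilde u)+Q(\tilde u,u)]\,ds$, where $\tilde u=\partial_x\tilde h$. Suppose that $|u|\ge M+2$. If $|\tilde u|\ge M+1$, then $\chi(\tilde u)=1$. Otherwise, the interval between $\tilde u$ and $u$ contains $[M+1,M+2]$ or its reflection, and so $Q(\tilde u,u)\ge ce^{-C_HM}$. Therefore
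\[
\E\int_0^n\one\{|u|\ge M+2\}\,ds\le Cne^{C_HM-c_0M^2/4}.
\]
Multiplying by $e^{C_HM}$ and summing over integers $M$ proves \eqref{eq:palm}.

\emph{Step 2.} Let $\eps,\delta\in(0,1)$. Let $h^\pm$ be the flat solution of slope $a\pm\delta$ for the Hamiltonian $H(p)\mp\eps p$, and put $\eta^\pm=\partial_xh^\pm-u$. Add the identities \eqref{eq:ito} for $\tilde h=h^+$ and $\tilde h=h^-$. The initial terms $\pm\delta X_n$ cancel, and we obtain
\begin{equation}\label{eq:second}
\E(h^++h^--2h_a)(n,0)=\sum_\pm\E\int_0^n\big[\pm\eps\eta^\pm-Q(u+\eta^\pm,u)\big]\,ds.
\end{equation}
Let $\gamma(u)=c_He^{-C_H(|u|+1)}$. Then $Q(u+\eta,u)\ge\frac12\gamma(u)\min\{\eta^2,|\eta|\}$, so
\[
\eps|\eta|-Q(u+\eta,u)\le\frac{\eps^2}{2\gamma(u)}+\eps|\eta|\,\one\{\gamma(u)<2\eps\}.
\]
Take $n=\lceil\eps^{-4}\rceil$. By \eqref{eq:palm}, the first term contributes at most $Cn\eps^2$ to \eqref{eq:second}. By \eqref{eq:static} and \eqref{eq:tail}, the second contributes at most $Cn^2e^{-c(\log\eps)^2}\le Cn\eps^2$.

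By \eqref{eq:homog} and \eqref{eq:shear}, the left side of \eqref{eq:second} equals
\[
-n\big[\Hb(a+\delta)+\Hb(a-\delta)-2\Hb(a)-2\eps\delta\big]+O(\sqrt n).
\]
Since $\sqrt n\le n\eps^2$, the second difference of $\Hb$ is at least $2\eps\delta-C\eps^2$. Choose $\eps=\delta/C$.
\end{proof}

\subsection{Roughness of the stationary solutions}

From now on, $R$ is nonincreasing on $[0,\infty)$.

\begin{lem}\label{lem:rough}
For every $b\in\R$ and $n\ge1$, the function $x\mapsto\Var(h_b(n,x)-h_b(n,0))$ is nondecreasing on $[0,\infty)$. There is $c_2>0$, independent of $b$, such that if $f\sim\nu_b$, then
\begin{equation}\label{eq:rough}
\E\big(f(x)-bx\big)_-\ge c_2\sqrt x\qquad\text{for all }x\ge2r.
\end{equation}
\end{lem}

\begin{proof}
Let $B_n(x)=h_b(n,x)-h_b(n,0)-bx$ with $x>0$. Run polymers $X^x$ and $X^0$ of $h_b$ from $(n,x)$ and $(n,0)$, with independent Brownian motions. Let $G=X^x-X^0$, and let $\tau$ be the first zero of $G$, with $\tau=\infty$ if there is none. By the strong Markov property, the two paths are exchangeable after time $\tau$. So odd functions of $G_j$ have mean zero on $\{\tau\le j\}$. Lemma~\ref{lem:ibp} and the sign of $R'$ give
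\begin{equation}\label{eq:positive}
\frac{d}{dx}\E B_n(x)^2=-2\,\E\,\omega(x,0)=2\sum_{j=1}^n\E\big[|R'(G_j)|;\,\tau>j\big]\ge0.
\end{equation}
This proves the first claim.

Choose a closed interval $J\subset(0,r)$ of positive length on which $|R'|\ge c$. If $x\ge r$, then $G$ visits the midpoint of $J$ before time $\tau$. The process $G$ is a Brownian motion with drift bounded by $2\Lambda$. So by Girsanov's theorem, after its first visit to the midpoint it stays in $J$ for one unit of time with conditional probability at least $c$. That unit of time contains a positive integer. Hence \eqref{eq:positive} is at least $c\,\P(\tau\le n-1)$ for $x\ge r$.

We claim that $\P(\tau\le n-1)\ge1/4$ when $n$ is large, depending on $x$. Exchangeability and spatial stationarity give $\E[G_j;\tau>j]=\E G_j=x$. Hence $\P(\tau>j,\,G_j>2x)\le1/2$. If the claim fails, then $\P(\tau>j,\,G_j\le2x)\ge1/4$ for every $j\le n-2$. On this event, the paths meet in the next unit of time with conditional probability at least some $c_x>0$. Summing over $j$ gives $(n-1)c_x/4\le1$, which is false for large $n$.

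By Fatou's lemma, $\liminf_n\E B_n(x)^2\ge c(x-r)$. By Theorem~\ref{thm:unique}, $B_n(x)$ converges in law to $Z=f(x)-bx$, and by \eqref{eq:brownian} its moments converge as well. So for $x\ge2r$ we have $\E Z=0$, $\E Z^2\ge cx$, and $\E Z^4\le Cx^2$. H\"older's inequality gives
\[
\E Z_-=\tfrac12\E|Z|\ge\tfrac12(\E Z^2)^{3/2}(\E Z^4)^{-1/2}\ge c_2\sqrt x.\qedhere
\]
\end{proof}

\subsection{Lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:kpz}\textup{(ii)}]
Let $a$ be regular, and assume as before that $\Hb'(a)=0$. By Lemma~\ref{lem:curvature}, $\Hb''(a)>0$. So there is $c_1>0$ such that $\Hb(a+\delta)-\Hb(a)\ge3c_1\delta^2$ for all small $\delta>0$. Given a large $x$, set
\[
\delta=\frac{c_2}{3\sqrt x},\qquad b=a+\delta,\qquad N=n\delta^3,\qquad y_0=-c_1n\delta.
\]
We assume that $N$ exceeds a large constant. Equivalently, $x\le\eps_0n^{2/3}$ for a small constant $\eps_0$. We will compare the increments of $h_a$ and $g_b$ over $[0,x]$ at time $n$.

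\emph{Step 1: the polymers end on opposite sides of $y_0$.} Let $X$ be the polymer of $h_a$ from $(n,0)$, and let $X'$ be the polymer of $g_b$ from $(n,x)$. By \eqref{eq:ell},
\begin{equation}\label{eq:side1}
\P(X_n\le y_0)\le CN^{-1/3},\qquad \delta^2\,\E|X_n-y_0|+\delta^2\,\E|X_n'-y_0|\le CN.
\end{equation}
The variable $X_n'-x$ has the law of the endpoint $Y$ of the polymer of $g_b$ from $(n,0)$. Apply Lemma~\ref{lem:exit} with $b'=a$, and use \eqref{eq:heights}, \eqref{eq:ell}, and \eqref{eq:randompoint}. This gives
\[
\E\big(\delta Y+3c_1n\delta^2\big)_+\le C\sqrt{n\delta}.
\]
Since $x\le c_1n\delta$ for large $N$, Markov's inequality yields
\begin{equation}\label{eq:side2}
\P(X_n'\ge y_0)\le\P(Y\ge-2c_1n\delta)\le CN^{-1/2}.
\end{equation}

\emph{Step 2: ordering the data.} Write $w_0(y)=g_b(0,y)-h_a(0,y)=\delta y+B(y)$, and define
\[
\psi_+(y)=\one\{y\ge y_0\}\Big(\max_{[y_0,y]}w_0-w_0(y)\Big),\qquad
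\psi_-(y)=\one\{y\le y_0\}\Big(w_0(y)-\min_{[y,y_0]}w_0\Big).
\]
These functions are continuous and nonnegative, and $w_0+\psi_+-\psi_-$ is nondecreasing. Let $\tilde g$ and $\tilde h$ be the solutions started from $g_b(0,\cdot)+\psi_+$ and $h_a(0,\cdot)+\psi_-$. Then $\tilde g\ge g_b$ and $\tilde h\ge h_a$. By Lemma~\ref{lem:contraction}(i), $(\tilde g-\tilde h)(n,\cdot)$ is nondecreasing. Hence
\begin{equation}\label{eq:sandwich}
h_a(n,x)-h_a(n,0)\le g_b(n,x)-g_b(n,0)+\mathcal E',
\end{equation}
where $\mathcal E'=(\tilde g-g_b)(n,x)+(\tilde h-h_a)(n,0)\ge0$. By \eqref{eq:concave},
\[
\E\mathcal E'\le\E\psi_+(X_n')+\E\psi_-(X_n).
\]

\emph{Step 3: the error.} Both $\psi_+$ and $\psi_-$ are bounded by the stationary process
\[
\Theta(y)=\sup_z\big(|B(z)-B(y)|-\delta|z-y|\big).
\]
On $[0,\delta^{-2}]$ we have $\Theta\le2\Theta(0)+2/\delta$. So by \eqref{eq:cone}, the supremum of $\delta\Theta$ over any interval of length $\delta^{-2}$ is bounded in $L^{16}(\P)$. Summing over a partition of $\R$ into such intervals, we get
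\[
\Theta(y)\le\delta^{-1}\Xi\,\big(1+\delta^2|y-y_0|\big)^{1/8}\quad\text{for all }y,\qquad\text{with }\E\Xi^{16}\le C.
\]
The function $\psi_+$ vanishes to the left of $y_0$, and $\psi_-$ vanishes to the right. H\"older's inequality with exponents $4,4,2$, together with \eqref{eq:side1} and \eqref{eq:side2}, now gives
\[
\E\mathcal E'\le C\delta^{-1}N^{1/8}\big(N^{-1/4}+N^{-1/6}\big)\le C\sqrt x\,N^{-1/24}.
\]

\emph{Step 4: conclusion.} Let $B_n(x)=h_a(n,x)-h_a(n,0)-ax$. By \eqref{eq:sandwich} and \eqref{eq:rough},
\[
\E B_n(x)_-\ge c_2\sqrt x-\delta x-\E\mathcal E'\ge\tfrac13c_2\sqrt x
\]
once $N$ is large enough. Thus $\Var B_n(x)\ge cx$ for $C\le x\le\eps_0n^{2/3}$. By the monotonicity in Lemma~\ref{lem:rough}, it follows that
\[
\Var B_n(x)\ge c\min\{x,n^{2/3}\}\qquad\text{for all }n,x\ge C.
\]
The matching upper bound follows from \eqref{eq:brownian}, part (i), and the inequality $\Var B_n(x)\le4\Var h_a(n,0)$. This last inequality also gives $\Var h_a(n,0)\ge cn^{2/3}$. Finally, \eqref{eq:variance} gives $\E|X_n|\ge cn^{2/3}$ for large $n$.
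\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Aro68} D.~G. Aronson, Non-negative solutions of linear parabolic equations, \emph{Ann. Scuola Norm. Sup. Pisa} 22 (1968), 607--694.
\bibitem{BCK14} Y. Bakhtin, E. Cator, and K. Khanin, Space-time stationary solutions for the Burgers equation, \emph{J. Amer. Math. Soc.} 27 (2014).
\bibitem{BD23} Y. Bakhtin and D. Dow, Differentiability of the effective Lagrangian for Hamilton--Jacobi--Bellman equations in dynamic random environments, arXiv:2305.17276.
\bibitem{BK18} Y. Bakhtin and K. Khanin, On global solutions of the random Hamilton--Jacobi equations and the KPZ problem, \emph{Nonlinearity} 31 (2018).
\bibitem{BL19} Y. Bakhtin and L. Li, Thermodynamic limit for directed polymers and stationary solutions of the Burgers equation, \emph{Comm. Pure Appl. Math.} 72 (2019).
\bibitem{BKS12} M. Bal\'azs, J. Komj\'athy, and T. Sepp\"al\"ainen, Microscopic concavity and fluctuation bounds in a class of deposition processes, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 48 (2012).
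\bibitem{BQS11} M. Bal\'azs, J. Quastel, and T. Sepp\"al\"ainen, Fluctuation exponent of the KPZ/stochastic Burgers equation, \emph{J. Amer. Math. Soc.} 24 (2011).
\bibitem{Bog98} V.~I. Bogachev, \emph{Gaussian Measures}, American Mathematical Society, 1998.
\bibitem{CG06} E. Cator and P. Groeneboom, Second class particles and cube root asymptotics for Hammersley's process, \emph{Ann. Probab.} 34 (2006).
\bibitem{CP15} E. Cator and L.~P.~R. Pimentel, On the local fluctuations of last-passage percolation models, \emph{Stochastic Process. Appl.} 125 (2015).
\bibitem{Cha21} S. Chatterjee, Superconcentration in surface growth, arXiv:2103.09199.
\bibitem{DDGLR} T.~D. Drivas, A. Dunlap, C. Graham, J. La, and L. Ryzhik, Invariant measures for stochastic conservation laws on the line, arXiv:2201.12641.
\bibitem{DGR21} A. Dunlap, C. Graham, and L. Ryzhik, Stationary solutions to the stochastic Burgers equation on the line, \emph{Comm. Math. Phys.} 382 (2021).
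\bibitem{EKMS00} W. E, K. Khanin, A. Mazel, and Ya. Sinai, Invariant measures for Burgers equation with stochastic forcing, \emph{Ann. of Math.} 151 (2000).
\bibitem{GIKP05} D. Gomes, R. Iturriaga, K. Khanin, and P. Padilla, Viscosity limit of stationary distributions for the random forced Burgers equation, \emph{Mosc. Math. J.} 5 (2005).
\bibitem{GK22} Y. Gu and T. Komorowski, Gaussian fluctuations of replica overlap in directed polymers, arXiv:2201.07097.
\bibitem{GQ24} Y. Gu and J. Quastel, Integration by parts and invariant measure for KPZ, arXiv:2409.08465.
\bibitem{JRS26} C. Janjigian, F. Rassoul-Agha, and T. Sepp\"al\"ainen, Differentiability of the shape function in the planar corner growth model, arXiv:2611.33433.
\bibitem{KPZ86} M. Kardar, G. Parisi, and Y.-C. Zhang, Dynamic scaling of growing interfaces, \emph{Phys. Rev. Lett.} 56 (1986).
\bibitem{LSU} O.~A. Lady\v{z}enskaja, V.~A. Solonnikov, and N.~N. Ural'ceva, \emph{Linear and Quasi-linear Equations of Parabolic Type}, American Mathematical Society, 1968.
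\bibitem{LNS23} B. Landon, C. Noack, and P. Sosoe, KPZ-type fluctuation exponents for interacting diffusions in equilibrium, \emph{Ann. Probab.} 51 (2023).
\bibitem{Li26} L. Li, Global solutions for continuous-time Burgers equations and infinite-volume polymer measures, arXiv:2611.08355.
\bibitem{Nua06} D. Nualart, \emph{The Malliavin Calculus and Related Topics}, 2nd ed., Springer, 2006.
\bibitem{OAI26} OpenAI, Strict convexity and differentiability of the planar exponential first-passage limit shape, preprint, 2026, \texttt{github.com/openai/math}.
\end{thebibliography}

\end{document}
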